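\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf \Large Existence of generalized Whittaker models}

\centerline{\bf \Large for orthogonal groups}

\centerline{\bf \Large and central values of $L$-series}

Let $F$ be a number field with ring of adeles $\A$. Let $V$ be a nondegenerate quadratic space over $F$ of arbitrary Witt index, other than the hyperbolic plane $\HH$. For a space of dimension $2n$ we write $\delta_V$ for the quadratic character attached to $(-1)^n\det V$. Quadratic characters may be trivial. We call two automorphic representations of $SO(V)$ weakly equivalent if at almost all places they agree up to conjugation by $O(V)$.

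The weak equivalence classes in the discrete spectrum are labelled by {\it discrete parameters}
$$\psi=\boxplus_{b\geq 1}\ \phi_b\boxtimes S_b\ .$$
Here $S_b$ is the $b$-dimensional irreducible representation of $SL(2)$, and $\phi_b$ is a possibly empty sum of distinct selfdual cuspidal representations of general linear groups. These are symplectic for $b\equiv\dim V$ mod $2$ and orthogonal otherwise. If $d_b$ and $\omega_b$ denote the degree and the central character of $\phi_b$, one requires $\sum b\,d_b=2[\dim V/2]$, and $\prod\omega_b=\delta_V$ for even $\dim V$. Let $\cA_\psi(V)$ be the space of square integrable automorphic forms with parameter $\psi$. Put
$$r_b=d_b+d_{b+1}+\cdots\ .$$
The Barbasch--Vogan dual $\lambda(\psi)$ is the largest orthogonal partition dominated by $(r_1+1,r_2,r_3,\dots)$ for odd $\dim V$, and by $(r_1,r_2,r_3,\dots)$ for even $\dim V$.

Fix a nontrivial character $e$ of $\A/F$. On $\g=so(V)$ put $(x,y)=\frac12 tr(xy)$ and $e_x(\exp y)=e((x,y))$. A nilpotent $f\in\g(F)$ belongs to an $sl_2$-triple $(f^+,h,f)$, and $h$ grades $\g$. The {\it generalized Whittaker coefficient} $\cF_f$ is the integral against $\overline{e_f}$ over $N(F)\backslash N(\A)$, where $N=\exp\g_{\geq2}$.

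Weissauer \cite{W}, theorem 1, proved that a cuspidal representation of $GSp(4)$ over $\mathbb Q$, which is not CAP and is in the discrete series at infinity, is weakly equivalent to a globally generic one. For quasisplit classical groups and $\psi=\phi_1$ the corresponding statement now follows from \cite{A} and \cite{GRS}; see \cite{JL1}, section 3. For other parameters there are no Whittaker models. Jiang \cite{J}, conjecture 4.2, predicts for quasisplit groups that $\lambda(\psi)$ bounds the Jordan types of all $f$ with $\cF_f\neq0$ on $\cA_\psi(V)$, and that this bound is attained. See \cite{JL3} for the bound, and \cite{JL1}, \cite{JL2} for families of residual representations of symplectic groups which attain it.

We decide the existence problem for every $V$, every $\psi$ and every rational element $f$ of type $\lambda(\psi)$. Call $b\geq1$ {\it relevant} if $b\equiv\dim V$ mod $2$, and if $r_b$ is even or $\phi_b\neq0$. Decompose $V$ under the $sl_2$-triple, and let $V_b$ be the sum of the Jordan blocks of size less than $r_b$. For relevant $b$ this space has even dimension, and we put
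$$\chi_b(f)=\delta_{V_b}\cdot\prod_{c>b}\omega_c\ .$$

{\bf Theorem 1}. {\it Let $\psi$ be a discrete parameter for $V$ and let $f\in\g(F)$ have Jordan type $\lambda(\psi)$. There is an irreducible representation in $\cA_\psi(V)$ on which $\cF_f$ is nonzero if and only if every relevant $b$ satisfies}
$$\chi_b(f)=1\quad (r_b\ \mbox{\it even}),\qquad\quad L\bigl(\tfrac12,\phi_b\otimes\chi_b(f)\bigr)\neq0\quad (r_b\ \mbox{\it odd}).$$

If one asks only for the Jordan type, this gives the exact form which the theorem of \cite{W} takes when CAP representations are allowed.

{\bf Theorem 2}. {\it Let $\Pi$ be an irreducible representation in the discrete spectrum of $SO(V)$, with parameter $\psi$. The following are equivalent.
\begin{enumerate}
\item $\Pi$ is weakly equivalent to a discrete automorphic representation of the quasisplit inner form with a nonzero coefficient of type $\lambda(\psi)$.
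\item For every relevant $b$ with odd $r_b$ there is a quadratic character $\chi$ such that $L(\frac12,\phi_b\otimes\chi)\neq0$.
\end{enumerate}}

Nothing is assumed at the archimedean or the ramified places. For $\psi=\phi_1$ the second condition is empty, so that for $\dim V=5$ we recover the generic representation of \cite{W} in the case of trivial central character. For the Saito--Kurokawa parameters of $SO(5)$, theorem 1 is the relation between Fourier coefficients and central values known from \cite{P} and \cite{Wa}.

The sufficiency of the conditions is proved by extending the descent of Ginzburg, Rallis and Soudry \cite{GRS}. The residues we use are of the kind studied by M\oe glin \cite{M}, and the way the parameters change is the one predicted in \cite{GGP}. The main point is the necessity of the central values. For this we pass to a larger orthogonal group and extract from it a generic cusp form on the metaplectic group $Mp(d_b)$, whose parameter involves $\phi_b$ alone. In the simplest case this is the Fourier--Jacobi coefficient of a form of low rank used by Li \cite{Li}. The underlying geometry is the cancellation of rows and columns of Kraft and Procesi \cite{KP}.

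\underbar{Proof of theorem 1}: We first formulate two lemmas on Fourier coefficients and theorems 3, 4 and 5, and deduce theorems 1 and 2 from them. Their proofs follow afterwards.

{\it The classification}. From the endoscopic classification we need the following. Every discrete automorphic representation of $SO(V)$, and every genuine one of a metaplectic group, has almost everywhere the Satake parameters of a discrete parameter. For a given parameter only finitely many infinitesimal characters occur.

For quasisplit groups this is contained in \cite{A}, theorem 1.5.2, whose remaining hypotheses are supplied by the preprints \cite{AG} and \cite{HD}. Gan and Ichino \cite{GI}, theorem 1.1, deduce the metaplectic case by a theta lift in the stable range. This lift preserves the discrete spectrum \cite{Li}, and it only adds one long summand to the Satake parameters and the infinitesimal character. The same argument, with a lift to a large symplectic or metaplectic group, applies to every $V$. See \cite{CZ} for even dimension.

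{\it Notations}. Automorphic forms are smooth and of uniform moderate growth, but need not be $K_\infty$-finite. We say that $(\psi,f)$ {\it occurs} if $\cF_f\neq0$ on $\cA_\psi(V)$. Then $\cF_f$ is nonzero on some irreducible summand. Let $\psi^\pm$ be obtained from $\psi$ by replacing each $S_b$ by $S_{b\pm1}$, where $S_0=0$. The {\it size} of a summand $\rho\boxtimes S_c$ is $c$.

For odd $k$ let $[k]_a$ denote a single Jordan block of size $k$ whose vector of weight zero has norm $a$. Let $[p,p]$ denote the nilpotent element of $so(\HH^p)$ which is regular on each of two dual Lagrangians. For odd $p$ we have $[p,p]\cong[p]_a\oplus[p]_{-a}$ for every $a\in F^*$.

Suppose $V=B\perp V'$, and $f_B\in so(B)$ is a sum of odd blocks. The {\it descent} $D_B\varphi$ is the function $g\mapsto\cF_{f_B}(g\varphi)$ on $SO(V')(\A)$.

Suppose $X\subseteq V$ is isotropic of dimension $p$, with stabilizer $P$, and $\ell$ is a Fourier coefficient along a unipotent subgroup of $SO(X^\perp/X)$. Let $\varphi_P$ be the normalized constant term. We obtain $\cW_{p,\ell}(\varphi)$ by applying to $\varphi_P$ the Whittaker coefficient on $GL(X)$ and the coefficient $\ell$. For $\ell=\cF_{f'}$ we write $\cW_{p,f'}$.

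{\bf Lemma 1}. {\it Let $\Pi$ be a right invariant space of smooth functions on $SO(V)(F)\backslash SO(V)(\A)$.
\begin{enumerate}
\item[(a)] If $\cW_{p,f'}\neq0$ on $\Pi$, then $\cF_{[p,p]\oplus f'}\neq0$ on $\Pi$.
\item[(b)] If $\cF_{f_B\oplus f'}\neq0$ on $\Pi$, then $\cF_{f'}\neq0$ on $D_B\Pi$.
\item[(c)] Let $p$ be even and $\cW_{p,f'}\neq0$ on $\Pi$. For each $a$ there is a block $B$ of type $[p-1]_{-a}$ such that $\cF_{[p+1]_a\oplus f'}\neq0$ on $D_B\Pi$.
\item[(d)] Let $p$ be even, $\dim V$ odd, and all blocks of $f'$ smaller than $p$. If $\cF_{[p,p]\oplus f'}\neq0$ on $\Pi$, the same holds for $[p+1]_a\oplus[p-1]_{-a}\oplus f'$ with some $a$.
\end{enumerate}}

{\it Marked forms}. Let $J$ be a set of summands $\rho\boxtimes S_c$ of $\psi$ with $c\geq2$. Put
$$\Sigma_J=\boxplus_J\ \rho\,|\cdot|^{-(c-1)/2}\ ,$$
and let $p$ be its degree. We call $\varphi\in\cA_\psi(V)$ {\it $J$-marked for $\ell$} if $\cW_{p,\ell}(\varphi)\neq0$ and the following holds outside a finite set of places. Applying a spherical Hecke operator of $GL(X)\times SO(X^\perp/X)$ to $\varphi_P$ multiplies the value of $\cW_{p,\ell}$ by a character of the Hecke algebra, whose $GL(X)$-part is $\Sigma_J$. For $J=\emptyset$ a marked form exists as soon as $\ell\neq0$ on $\cA_\psi(V)$.

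{\bf Lemma 2}. {\it Let $\dim V$ be even. Suppose $(\psi,[p,p]\oplus f')$ occurs and the blocks of $f'$ have size at most $p$.
\begin{enumerate}
\item[(a)] If $p=r_1$, then $\cW_{p,f'}\neq0$ on $\cA_\psi(V)$.
\item[(b)] If $d_1=1$, $d_2=0$ and $p=r_1-1$, then there is a $J$-marked form for $\cF_{f'}$, where $J$ consists of all summands except $\phi_1$.
\end{enumerate}}

{\bf Theorem 3}. {\it Suppose $\cA_\psi(V)$ contains a $J$-marked form for $\ell$. Let $\rho\boxtimes S_c$ be a summand of $\psi$ outside $J$, or let $c=0$. Assume that replacing it by $\rho\boxtimes S_{c+2}$ gives a discrete parameter $\psi'$ for $V\perp\HH^{\deg\rho}$. Assume that each summand $\rho'\boxtimes S_a$ outside $J$ has either $a\leq c$, or $a=c+1$ and $L(\frac12,\rho\times\rho')\neq0$. Then $\cA_{\psi'}(V\perp\HH^{\deg\rho})$ contains a form which is $J\cup\{\rho\boxtimes S_{c+2}\}$-marked for $\ell$.}

We mostly use this as follows. Starting from $J=\emptyset$, we apply it to all summands above a given size, in the order of decreasing size. If all summands have been treated, we may go on and add new ones $\rho\boxtimes S_2$. No central values intervene. We call this process {\it raising}. If $\ell\neq0$ on the old space, then $\cW_{p,\ell}\neq0$ on the new one, where $p$ is the sum of the degrees of the $\rho$ involved.

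{\bf Theorem 4}. {\it Let $V=B\perp V'$, where $B$ is a single block of size $k$, and suppose $D_B\cA_\psi(V)\neq0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\dim V$ is even and $k=r_1-1$;
\item[(b)] $\dim V$ is odd, $r_1$ is even and $k=r_1+1$;
\item[(c)] $\dim V$ and $r_1$ are odd, $k=r_1$, and $\chi=\delta_{V'}\prod_{c>1}\omega_c$ is not a summand of $\phi_2$.
\end{enumerate}
Put $\psi'=\psi^-$ in the first two cases and $\psi'=\psi^-\boxplus\chi$ in the third. Then $\psi'$ is a discrete parameter for $V'$, and $D_B\cA_\psi(V)\subseteq\cA_{\psi'}(V')$. In particular $\delta_{V'}=\prod_{c>1}\omega_c$ in case (b).}

{\bf Theorem 5}. {\it Let $\dim V$ and $r_1$ be odd and $\phi_1\neq0$. Let $V=B\perp V'$, where $B$ is a single block of size $r_1$. If $D_B\cA_\psi(V)\neq0$, then $L(\frac12,\phi_1\otimes\chi)\neq0$ for $\chi=\delta_{V'}\prod_{c>1}\omega_c$.}

{\it The shape of $\lambda(\psi)$}. The degree $d_b$ is even for $b\equiv\dim V$ mod $2$, and $r_1$ is even for even $\dim V$. Hence the usual algorithm for collapsing a partition, read from the top, gives for $\psi\neq0$
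$$\begin{array}{lll}
\mbox{I.}&\dim V\mbox{ odd, }r_1\mbox{ even:}&\lambda(\psi)=(r_1+1,\lambda(\psi^-)),\\
\mbox{II.}&\dim V\mbox{ even, }\phi_1\neq0:&\lambda(\psi)=(r_1-1,\lambda(\psi^-)),\\
\mbox{III.}&\dim V\mbox{ even, }\phi_1=0:&\lambda(\psi)=(r_1,r_1,\lambda(\psi^{--})),\\
\mbox{IV.}&\dim V\mbox{ odd, }r_1\mbox{ odd:}&\lambda(\psi)=(r_1,r_2,\lambda(\psi^{--})).
\end{array}$$
In I and II let $(V',f')$ be the complement of the first block. In III and IV let $(V'',f'')$ be the complement of the first two blocks.

The removed blocks do not belong to any $V_b$ with $b$ relevant, and pairs of even blocks are hyperbolic. So the conditions of theorem 1 for $(\psi,f)$ are those for $(\psi^-,f')$, respectively $(\psi^{--},f'')$, together with the following ones. In case I the condition for $b=1$ says that $\psi^-$ is a parameter for $V'$. In case III the condition for $b=2$ is automatic. In case IV with $\phi_1\neq0$ there is the central value for $b=1$. The same recursion shows that $\dim V_b$ is even for relevant $b$.

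{\it The conditions are sufficient}. We use induction on $\dim V$. The case $\psi=0$ is trivial. Write $r=r_1$.

In case I we have $f=[r+1]_a\oplus f'$, and $(\psi^-,f')$ occurs. Raise $\psi^-$ to $\psi^+$. Then $\cW_{r,f'}\neq0$ on $\cA_{\psi^+}$. Lemma 1(c) and theorem 4(a) show that $(\psi,f)$ occurs.

In case II we again raise $\psi^-$ to $\psi^+$. By lemma 1(a) and (d), the pair $(\psi^+,[r+1]_a\oplus[r-1]_{-a}\oplus f')$ occurs for some $a$. By lemma 1(b) and theorem 4(b), $(\psi,[r-1]_{-a}\oplus f')$ occurs on a space of discriminant $\prod\omega_b=\delta_V$. This determines $a$ modulo squares, so the nilpotent element is $f$.

In case III we raise $\psi^{--}$ to $\psi$ and apply lemma 1(a).

In case IV write $f=[r]_a\oplus f'$ and $f'=[r_2]_{a'}\oplus f''$. Let $V'$ be the space of $f'$. Put $\chi=\delta_{V'}\prod_{c>1}\omega_c$ and $\theta=\boxplus_{b\geq2}\,\phi_b\boxtimes S_b$. Raising $\psi^{--}$ shows that $(\theta,[r_2,r_2]\oplus f'')$ occurs. Now $\theta^+\boxplus\chi$ is a discrete parameter for $V'\perp\HH^{r_2}$, and $(\theta^+\boxplus\chi)^-=\theta$. So the construction of case II shows that $(\theta^+\boxplus\chi,[r_2,r_2]\oplus f')$ occurs.

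By lemma 2(b) there is a marked form for which only $\chi$ is unmarked. Since $L(\frac12,\phi_1\otimes\chi)\neq0$, theorem 3 with $c=0$ applies to the summands of $\phi_1$, one after the other. Hence $\psi^+\boxplus\chi$ occurs with $[r,r]\oplus f'\cong[r]_{-a}\oplus f$. Lemma 1(b) and theorem 4(a) finish this case.

{\it The conditions are necessary}. Suppose $(\psi,f)$ occurs. We use induction on the number of nonzero $\phi_b$, and then on $\dim V$. In cases I and II, lemma 1(b) and theorem 4 show that $\psi^-$ is a parameter for $V'$ and that $(\psi^-,f')$ occurs. In case III, lemma 2(a), lemma 1(c) and theorem 4(a) show that $(\psi^-,[r_1+1]_1\oplus f'')$ occurs. Its conditions include those for $(\psi^{--},f'')$.

In case IV suppose first $\phi_1=0$, so that $r_1=r_2$. A binary form represents infinitely many square classes. We can therefore choose the first block so that $\chi$ is not a summand of $\phi_2$. Two descents, by theorem 4(c) and 4(a), show that $(\psi^{--},f'')$ occurs.

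If $\phi_1\neq0$, lemma 1(b) and theorem 5 give the condition for $b=1$. Now raise all summands of size at least $2$. The new parameter occurs with $[r_2,r_2]\oplus f$ and has no summand of size $2$. So we may descend along the first two blocks of $f$, and we find that $(\theta,[r_2,r_2]\oplus f'')$ occurs. The induction hypothesis applies to $\theta$ and gives the conditions for $b\geq3$.

\underbar{Proof of theorem 2}: By theorem 1 it suffices to find a quasisplit space and an element $f$ of type $\lambda(\psi)$ for which $\chi_b(f)$ is trivial for even $r_b$ and is prescribed for odd $r_b$. Build the space from the smallest blocks upwards, following I--IV. When an odd block makes the dimension even, choose its norm so as to obtain the required discriminant. When it makes the dimension odd, choose its norm so that the space becomes split. All spaces obtained in this way are quasisplit. This proves theorem 2.

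It remains to prove lemmas 1 and 2 and theorems 3, 4 and 5.

{\it Exchange of roots}. We use the root exchange of \cite{GRS} in the form given to it in \cite{GGS} and \cite{GK}. Let $z$ be a semisimple element with integral eigenvalues which commutes with the triple $(f^+,h,f)$. Let $N'$ be a unipotent subgroup of the centralizer of the triple, whose Lie algebra is spanned by vectors of positive $z$-weight. For $t>0$ let $\g^t_w$ be the weight spaces of $h+tz$, and put
$$U_t=N'\cdot\exp\g^t_{>1}\ .$$
For large $t$ this group is constant, and we call it $U_\infty$. Decompose $\g^t_1=\g^+\oplus\g^0\oplus\g^-$ by the sign of the $z$-weight. Then $U_{t\pm\varepsilon}=U_t\exp\g^\pm$ for small $\varepsilon>0$.

The form $(f,[\cdot,\cdot])$ on $\g_1^t$ pairs opposite $z$-weights. Its radical $R$ is the intersection of $\g^t_1$ with the centralizer $\g^f$. It lies in $\g^+$, because the $h$-weights of $\g^f$ are $\leq0$. The theory of the Heisenberg group now gives two rules. They hold for global coefficients with respect to $e_f$ and for local coinvariants.

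(E1) All extensions of $e_f$ from $U_t$ to $U_{t-\varepsilon}$ are conjugate under $\exp\g^+$. Hence, if the coefficient along $U_{t+\varepsilon}$ is nonzero, so is the one along $U_{t-\varepsilon}$.

(E2) Suppose $R$ acts trivially on the coefficient along $U_t$. Then the global coefficient along $U_{t-\varepsilon}$ is the integral over $\g^-(\A)$ of the one along $U_{t+\varepsilon}$, and the two local modules are isomorphic. In passing from $t+\varepsilon$ to $t-\varepsilon$, the action of an element $m$ which preserves the data is multiplied by $|\det(m|\g^-)|$.

If $H$ is semisimple with rational eigenvalues and $[H,x]=-2x$, let $\cF_{H,x}$ be the coefficient for $e_x$ along $\exp(\g_{>1}+\g_1\cap\g^x)$, with weights taken for $H$. For $H=h+tz$ and $x=f$ this group lies in $U_{t+\varepsilon}$. So (E1) with $N'=1$ gives:

(E3) If $\cF_{h+tz,f}$ is nonzero for large $t$, it is nonzero for all $t\geq0$.

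{\bf Lemma 3}. {\it Suppose the $z$-weights of $N'$ are at least $2$. Let $x=f+x'$ have weight $-2$ for $h+z$, where all $z$-weights of $x'$ are negative. If $\cF_{h+z,x}\neq0$ on $\Pi$, then the coefficient for $(U_\varepsilon,e_x)$ is nonzero on $\Pi$.}

{\it Proof}. At $t=1$ the space $\g^-$ is isotropic for $(x,[\cdot,\cdot])$, since $x$ pairs only with $z$-weights $\geq0$. So the coefficient for $(U_{1-\varepsilon},e_x)$ is nonzero.

Let $t<1$. The weights of $x'$ for $h+tz$ exceed $-2$, so $x'$ vanishes on $[\g^t_{\geq1},\g^t_{\geq1}]$. It also vanishes on $[y,w]$ for $y\in Lie(N')$ and a weight vector $w\in\g^t_{\geq1}$. Indeed, if $w$ has $z$-weight $\geq0$, the bracket has weight at least $3$ for $h+z$. Otherwise it has $h$-weight at least $2$, whereas the $h$-weights of $x'$ exceed $-2$. Thus $e_x$ is a character of $U_t$ with the same commutator form as $e_f$, and (E1) applies to it. This proves the lemma.

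{\it Proof of lemma 1}. Let $Z$ act by $\pm1$ on the two Lagrangians of $[p,p]$ and by zero on the complement. Then $\cW_{p,f'}=\cF_{h+tZ,[p,p]\oplus f'}$ for large $t$, so (a) follows from (E3). Part (b) is lemma 3 with $f=f_B$ and $x'=f'$, where $z$ and $N'$ come from the triple of $f'$. Part (d) is the raising of orbits of \cite{JLS}, sections 6 and 7. The integer which must be odd there is the sum of the odd block sizes of $f'$.

For (c) put $k=p-1$. Let $B=[k]_{-a}$ have the weight basis $b_j$ with $f_Bb_j=b_{j-2}$. Let $B'=[k+2]_a$ have the analogous basis $b'_j$, with $\langle b'_i,b'_j\rangle=-\langle b_i,b_j\rangle$ for $|i|,|j|<k$. Define $u\in so(B\perp B')$ by $b'_{k+1}\mapsto b_{k-1}$ and $b_{1-k}\mapsto-b'_{-k-1}$, and by zero on the other basis vectors. Then $f_B+f_{B'}+u$ is regular nilpotent on each of the Lagrangians
$$\langle b'_{k+1},\,b'_j+b_j\rangle\quad\mbox{and}\quad\langle b'_j-b_j,\,b'_{-k-1}\rangle\qquad(|j|<k).$$
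So we can identify $x=f_B+(f_{B'}+f'+u)$ with $[p,p]\oplus f'$. Let $h$, $z$ and $h_x$ be the neutral elements of $f_B$, $f_{B'}+f'$ and $x$. Then $h+z=h_x+Z$, hence $\cF_{h+z,x}\neq0$ by (E3). Now apply lemma 3, and note that $e_u$ is trivial on $U_\varepsilon$. This proves lemma 1.

{\it Square integrability}. Let $\rho_1|\cdot|^{x_1}\otimes\dots\otimes\rho_q|\cdot|^{x_q}\otimes\sigma$ be a cuspidal datum in a normalized constant term, with $\rho_i$ unitary and $x_i$ real. We call the sequence of the $\rho_i|\cdot|^{x_i}$ a {\it word} of the form, and its terms {\it letters}. We allow all isotropic flags, of both kinds if $V$ is split of even dimension. By Langlands' criterion (\cite{MW3}, I.4.11), a form is square integrable if and only if all partial sums $\sum_{i\leq j}x_i\deg\rho_i$, $j\geq1$, of all its words are negative.

{\bf Lemma 4}. {\it Let $\varphi$ be a smooth function of uniform moderate growth on $SO(V)(F)\backslash SO(V)(\A)$. Suppose that at almost all places it is a generalized Hecke eigenfunction for a discrete parameter $\psi$. Then $\varphi$ is an automorphic form. Either it lies in $\cA_\psi(V)$, or one of its words begins with a segment $\rho|\cdot|^x,\rho|\cdot|^{x+1},\dots,\rho|\cdot|^y$ where $x+y\geq1$.}

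{\it Proof}. Pair a constant term of $\varphi$ with a cuspidal Hecke eigenform on the Levi group. This gives a function on the real split centre. The Hecke algebra of the Levi group is finite over that of $SO(V)$. So the function is finite under translation by $\log q_v$ times the cocharacter lattice, where $q_v$ is the order of the residue field. Using two residue characteristics we see that it is an exponential polynomial, of degree bounded in terms of $\varphi$.

Each exponent defines a cuspidal datum with the Satake parameters of $\psi$. By the classification and \cite{JS}, its letters are $\rho|\cdot|^x$ with $\rho$ taken from $\psi$ and $2x\in\mathbb Z$, and its infinitesimal character lies in a finite set. Hence an ideal of finite codimension in the centre of the enveloping algebra kills all cuspidal components of $\varphi$. By \cite{MW3}, I.3.7, it kills $\varphi$.

Suppose $\varphi$ is not square integrable. Let $t\geq0$ be the largest value of $\sum_{i\leq j}x_i\deg\rho_i/\sum_{i\leq j}\deg\rho_i$, and let $p$ be the smallest denominator for which it is attained. Consider the part with central exponent $|\det|^t$ in the constant term along $GL(p)$. Up to powers of $\log|\det|$ it is square integrable modulo the centre of $GL(p)$. By \cite{MW2} its words begin with segments centred at $t$. If $t>0$ we are done, since $x+y=2t$ is an integer.

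If $t=0$, choose a word for which the set of degrees with partial sum zero is maximal. On the corresponding proper Levi group, the part of the constant term with unitary central exponents is square integrable in the same sense. The classification then shows that $\psi$ contains some $\rho\boxtimes S_a\boxplus\rho^\vee\boxtimes S_a$. This is impossible for a discrete parameter, and the lemma is proved.

\underbar{Proof of theorem 3}: Write the larger space as $Y\oplus V\oplus Y^*$ and let $Q$ be the stabilizer of $Y$. Let $E(s)$ be an Eisenstein series induced from $\rho|\cdot|^s\otimes\cA_\psi(V)$. By \cite{La} we may use smooth holomorphic sections. Put $s_0=(c+1)/2$.

{\it The residue is square integrable}. By the formula for constant terms, each word of $E(s)$ arises from a word of $\cA_\psi(V)$ by inserting the letter $\rho|\cdot|^{\pm s}$. The term with $\rho|\cdot|^{s}$ in the first position is holomorphic, so it does not contribute to the residue at $s_0$.

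Suppose a word of the residue begins with a segment as in lemma 4. The sum of the exponents of this segment is at least $y>0$. So the segment contains the inserted letter. Deleting this letter leaves an initial piece of a word of $\cA_\psi(V)$ with sum $\geq0$, which must be empty. Thus the inserted letter is in the first position with a positive exponent, and this was excluded. By lemma 4 the residue lies in $\cA_{\psi'}$.

{\it The residue is marked}. Let $X\subseteq V$ belong to the given marked form. We compute the new coefficient $\cW$ for the space $X\oplus Y^*$, using a Whittaker flag which passes through $Y^*$. The group of integration contains the unipotent radical $\overline N$ opposite to $Q$.

Take the marked form, and a vector of $\rho$ with nonzero Whittaker coefficient, as inducing data. At a large finite set of places let the section be supported in $Q\overline N$ and be given there by a fixed function in $C_c^\infty(\overline N)$. Let it be spherical elsewhere. Then only the open cell contributes to $\cW(E(s))$, which unfolds to an integral over $\overline N(\A)$. The bad places contribute a constant, which we can make nonzero.

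Write the Satake parameters of $\psi$ as $\Sigma_J\oplus\psi_0\oplus\Sigma_J^\vee$. At a good place the integral consists of three steps. The first is the intertwining integral which moves $\rho|\cdot|^s$ past $\Sigma_J$. The second is the intertwining integral over $\psi_0$, which turns it into $\rho|\cdot|^{-s}$. The third is the Jacquet integral for $\Sigma_J\otimes\rho|\cdot|^{-s}$. The marking allows us to treat the constant term as a Hecke eigenform, because a spherical Whittaker function is determined by the values at $1$ of its Hecke translates. The formulas of Gindikin--Karpelevich and Casselman--Shalika give, with partial $L$-series,
$$\frac{L(s,\rho\times\Sigma_J^\vee)}{L(s+1,\rho\times\Sigma_J^\vee)}\cdot\frac{L(s,\rho\times\psi_0)\,L(2s,\rho,\tau)}{L(s+1,\rho\times\psi_0)\,L(2s+1,\rho,\tau)}\cdot\frac1{L(s+1,\rho\times\Sigma_J)}\ .$$
Here $\tau=Sym^2$ for odd $\dim V$ and $\tau=\Lambda^2$ for even $\dim V$. The product telescopes to
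$$\frac{L(2s,\rho,\tau)}{L(2s+1,\rho,\tau)}\cdot\frac{\prod_{\rho'\boxtimes S_a\notin J}L(s-\frac{a-1}2,\rho\times\rho')}{\prod_{\rho'\boxtimes S_a}L(s+\frac{a+1}2,\rho\times\rho')}\ ,$$
where $\rho'\boxtimes S_a$ runs over the summands of $\psi$. The marked summands have disappeared from the numerator, and with them all values to the left of $\frac12$.

At $s_0$ exactly one factor has a pole, and it is simple. This is $L(2s,\rho,\tau)$ if $c=0$, and the factor of $\rho\boxtimes S_c$ if $c>0$. All other factors are finite and nonzero: by absolute convergence, by the theorems of Jacquet--Shalika and Shahidi at $1$, and by our assumption at $\frac12$. So $\cW$ is nonzero on the residue. The same computation, applied to Hecke translates, gives the parameter $\Sigma_J\boxplus\rho|\cdot|^{-s_0}$. This proves theorem 3.

{\it The unramified components}. Let $\pi\subseteq\cA_\psi(V)$ be irreducible, and let $v$ lie outside a large finite set of places. Put $\nu=|\cdot|_v$, and let $\eta$ be the nontrivial unramified quadratic character. Then $\psi_v$ is a sum of $r_1$ terms $\xi\boxtimes S_a$ with characters $\xi$. We call $\xi\nu^{-(a-1)/2}$ the {\it first letter} of such a term.

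Form as many pairs $\xi\boxtimes S_a$, $\xi^{-1}\boxtimes S_{a'}$ as possible, where $a=a'$, or $\xi^2=1$ and $a\equiv a'$ mod $2$. To a pair attach the character $\zeta$ of $GL(\frac{a+a'}2)$ with the segment $\xi\nu^{-(a-1)/2},\dots,\xi\nu^{(a'-1)/2}$. Comparing Satake parameters shows that $\pi_v$ is a subquotient of
$$I=\zeta_1\times\dots\times\zeta_m\rtimes\pi_0\ ,$$
where $\pi_0$ is the spherical representation attached to the unpaired terms. There are at most two of these. If there is none, $\pi_0$ lives on the trivial group. If there is one, $\pi_0$ is a character.

If there are two, they are $S_a$ and $\eta\boxtimes S_{a'}$, and $V_v$ is nonsplit in the case of even dimension. Then $\pi_0$ lies in a regular principal series, to which \cite{R} applies. Its exponents are the shuffles of two increasing strings $\nu^{-(a-1)/2},\dots$ and $\eta\nu^{-(a'-1)/2},\dots$, which end at the exponent $-1$ or $-\frac12$. The orthogonal factors of its Jacquet modules are of the same kind, with shorter strings. Such a representation is generic only if both strings are empty, and it is a character if one of them is empty. It is always a subquotient of some $\zeta\rtimes1$.

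By the geometric lemma, a Jacquet module of $I$ is filtered by terms of the following shape. From each segment one removes an initial piece and a final piece, and the latter is inverted. From $\pi_0$ one takes a Jacquet module. The general linear factor is induced from the removed pieces, and the orthogonal factor from what remains.

In particular, suppose $\pi_0$ is a character, on a space of dimension at least $3$, and all segments have length at least $2$. Then the general linear factor is induced from at most $2m+1$ characters. This gives:

(G) A generic factor on $GL(p)$ requires $p\leq2m+1$. For $p=2m+1$ exactly one term has such a factor. It is induced from the first letters of the $2m$ paired terms and the first exponent of $\pi_0$.

{\it Wave front sets}. For a representation $I$ of finite length let $WF(I)\subseteq\g(F_v)$ be the support of the Fourier transform of its character germ. It is closed, and stable under multiplication by squares. If $I$ is induced from $\sigma$ and $\mathfrak n$ is the nilradical, then $WF(I)$ consists of conjugates of elements of $WF(\sigma)+\mathfrak n$. The next lemma is a variant of \cite{MW1}, I.11, with the same proof. Let $\varpi$ be a prime element.

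{\bf Lemma 5}. {\it Grade $\g$ by a semisimple element $H$ with rational eigenvalues, and let $x=\sum_{w\geq-2}x_w$. Suppose $I$ has nonzero coinvariants for $(\exp\g_{>1},e_x)$. Then for arbitrarily large $n$ the set $WF(I)$ contains an element $\sum_w\varpi^{n(w+2)}x_w+O(\varpi^n)$.}

{\it Proof}. Let $\Lambda$ be a graded lattice. For sufficiently divisible $n$ let $g_n$ be the element of the group which multiplies $\g_w$ by $\varpi^{nw}$. Take a vector with nonzero image in the coinvariants. For a large fixed $c$, the function $e_x$ is a character of $K_n=\exp(g_n^{-1}\varpi^{n+c}\Lambda)$. The part of $K_n$ of weight $\leq1$ fixes the vector and lies in the kernel of $e_x$. So the average of the vector over $K_n$ against $\overline{e_x}$ equals its average over $K_n\cap\exp\g_{>1}$, which is nonzero.

Hence $I$ contains the character $e_{g_nx}$ of $\exp(\varpi^{n+c}\Lambda)$. By the local character expansion, $WF(I)$ meets $g_nx+O(\varpi^{-n})$. Multiplying by $\varpi^{2n}$ proves the lemma.

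{\bf Lemma 6}. {\it Let $k=r$ or $k=r+1$. Let $f=[k,k]\oplus f'$, where the blocks of $f'$ have size at most $k$. Let $z$ be $\pm1$ on the Lagrangians of $[k,k]$ and zero on the complement. For $k=r$ put $N'=1$. For $k=r+1$ let $Lie(N')$ be the whole part of positive $z$-weight in the centralizer of the triple. Suppose $rank(x^r)\leq rank(f^r)$ for all $x\in WF(I)$. Then the hypothesis of (E2) holds for $I$ and all $t>0$.}

{\it Proof}. Otherwise $R$ acts at some $t$ through a nontrivial character $e_u$, which is trivial on $N'$. We can take $u$ in the centralizer of $f^+$, since this space is dual to $\g^f$. Write $u=u_1+u_2$, where $u_i$ has $z$-weight $-i$.

If $k=r+1$, the $h$-weights of $u$ are positive, which forces $t\geq1$. So in both cases $U_{t+\varepsilon}=\exp\g^{t+\varepsilon}_{>1}$, and $I$ has nonzero coinvariants for this group and $e_{f+u}$. By lemma 5, $WF(I)$ contains elements
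$$f+\varpi^{n(1-\varepsilon)}u_1+\varpi^{n(1-2\varepsilon)}u_2+O(\varpi^n)\ .$$
The dominant nonzero $u_i$ is therefore tangent at $f$ to the rank condition. This means that $\sum_jf^ju_if^{r-1-j}$ maps $\ker f^r$ into ${\rm im}\,f^r$. So $u_i$ is orthogonal to all endomorphisms
$$\sum_{j=0}^{r-1}f^{r-1-j}Af^j\ ,\qquad A\in Hom(V/{\rm im}\,f^r,\ker f^r).$$

Regard $V$ as an $F_v[T]$-module through $f$. The displayed endomorphisms span the module maps which factor through $F_v[T]/T^r$. A map between a block of size $r$ or $r+1$ and a block of size at most $r$ factors in this way. So does every noninvertible map between two blocks of size $r+1$. Together with $Lie(N')$, such maps span the part of $\g^f$ of positive $z$-weight. Hence $u_i=0$. This contradiction proves the lemma.

{\it Proof of lemma 2}. In case (a) take a place where $V$ is split. All terms of $\psi_v$ are paired and $p=2m$, so $x^p=0$ on $WF(I)$.

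In case (b) pair the terms other than $\phi_{1,v}$ among themselves. One term is left, and together with $\phi_{1,v}$ it defines a character $\pi_0$. Here $p=2m+1$, and again $x^p=0$ on $WF(I)$.

A nontrivial character of $R$ which occurs globally also occurs at $v$. So lemma 6 with $k=r=p$ allows us to apply (E2) globally. It leads from the coefficient along $U_\varepsilon$, which is nonzero together with $\cF_{[p,p]\oplus f'}$, to the coefficient along $U_\infty$. The latter is $\cW_{p,f'}$.

In case (b), statement (G) holds at almost all places. Thus the local Whittaker coinvariants of the Jacquet module come from a single representation induced from a character. The Bernstein centre of the Levi group acts on them by scalars, and on $GL(p)$ through $\Sigma_J$. So every form with $\cW_{p,f'}\neq0$ in an irreducible summand is marked. This proves lemma 2.

\underbar{Proof of theorem 4}: Let $\pi\subseteq\cA_\psi(V)$ be irreducible with $D_B\pi\neq0$.

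{\it Constant terms of the descent}. Let $X\subseteq V'$ be isotropic. Let $z$ be $\pm1$ on $X$ and a dual space $X^*$, and let $N'$ be the unipotent radical of the stabilizer of $X$ in $SO(V')$. For $f=f_B$, the coefficient along $U_\varepsilon$ is the constant term of the descent. The coefficient along $U_\infty$ is the descent of the constant term.

The radical $R$ lies in $Lie(N')$ except at $t=k$, where it contains $X\wedge\ker f_B$. A nontrivial character of this space singles out a hyperplane $X_1\subset X$ and enlarges $B$ to a block $B_1=B\perp\HH$ of size $k+2$. The groups $U_{k+\varepsilon}$ for $(B,X)$ and for $(B_1,X_1)$ coincide. By (E1) such a character can therefore occur only if $D_{B_1}\neq0$. For $\dim X=1$ its coefficient is $D_{B_1}$ itself.

If these characters do not occur, (E2) applies for all $t$. It contributes the factor $|\det|^{-(k-1)/2}$ on $GL(X)$. The square roots of the two modulus characters differ by $|\det|^{k/2}$. So we obtain:

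(T) If $D_{B_1}=0$, the normalized constant term commutes with $D_B$ up to the twist by $|\det|^{1/2}$.

This holds locally, and globally up to the integrations in (E2).

{\it The Satake parameters of the descent}. Fix a good place, and let $V_{an}$ be the anisotropic kernel of $V'_v$. Consider a constituent of a Jacquet module of $I$ along $GL(1)^n\times SO(B^\flat\perp V_{an})$, where $B^\flat=B\perp\HH^i$ is a single block. Its orthogonal factor $\sigma$ is a subquotient of $\zeta_1'\times\dots\times\zeta_m'\rtimes\sigma_0$. Here $\zeta'_j$ has length $k_j\geq0$, and $\sigma_0$ lives on a space $V_0$. Assume $D_{B^\flat}\sigma\neq0$. We claim that $i=0$ and all $k_j=1$.

Suppose $\dim V_{an}\leq1$. Then $\sigma$ is generic. So $k_j\leq1$ and $V_0$ is anisotropic, and
$$k+2i+\dim V_{an}=2\sum k_j+\dim V_0\leq2m+\dim V_0\ .$$
In case (b) with two unpaired terms we have $k=2m+3$, and this is impossible. In all other cases $k+\dim V_{an}=2m+\dim V_0$, which gives the claim.

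Suppose $\dim V_{an}=2$, so that we are in case (b) or (c). By lemma 5 the element $f_{B^\flat}$ lies in the wave front set of $\zeta_1'\times\dots\times\zeta_m'\rtimes\sigma_0$. Let $m'$ be the number of nonzero $k_j$. On this set $x^{2m'+3}=0$, and $x^{2m'+1}=0$ if $\sigma_0$ is a character. Hence $i=0$ and $m'=m$. If there are two unpaired terms, it also follows that $\sigma_0$ is not a character.

Moreover $V_0$ is not a line. Otherwise, for $x$ in the wave front set, all vectors in the image of $x^m$ would have norms represented by $V_0$. Then $B$ would be Witt equivalent to $V_0$, and $V_{an}=0$. Counting dimensions now gives $k_j=1$ for all $j$. It also shows that there is an unpaired term, and that each unpaired term leaves exactly its last exponent $-\frac12$ in $\sigma_0$. This proves the claim.

We use (T) for lines, after taking Jacquet modules for the remaining orthogonal group, and argue by induction on the Witt index. It follows that the descents of $\pi_v$ along the larger blocks have no Jacquet module for the Borel subgroup. It also follows that the exponents of $D_B\pi_v$ are the $GL(1)^n$-exponents of the constituents just described, multiplied by $\nu^{1/2}$.

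A segment $\xi\nu^x,\dots,\xi\nu^y$ which leaves $\xi\nu^u$ in $\sigma$ thus contributes
$$\xi\nu^{x+1/2},\dots,\xi\nu^{u-1/2}\quad\mbox{and the inverses of}\quad\xi\nu^{u+1/2},\dots,\xi\nu^{y-1/2}\ .$$
Whatever $u$ is, this is the Satake parameter of the pair with both sizes lowered by one. In the same way the string of an unpaired term $\xi\boxtimes S_a$ gives $\xi\boxtimes S_{a-1}$. In case (c) there is one more eigenvalue, and the determinant shows that it is $\chi_v$. In case (b) we have seen that $V'_v$ is split exactly if all terms are paired, that is, if $\prod_{c>1}\omega_{c,v}=1$.

{\it End of the proof}. Spherical vectors inject into the Jacquet module for the Borel subgroup. So $D_{B_1}\pi=0$ globally, $\psi'$ is a discrete parameter for $V'$, and the functions in $D_B\pi$ satisfy the hypothesis of lemma 4 for $\psi'$. The central exponents of $\pi$ along $GL(X)$ are negative powers of $|\det|$. By (T) those of $D_B\pi$ are less than $\frac12$. This excludes the second alternative of lemma 4 and proves theorem 4.

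\underbar{Proof of theorem 5}: Put $d=d_1=2n$, $r=r_2$ and $k=r+1$. Then $r$ is odd, and $B=[r+d]_a$ for some $a$.

{\it Enlarging the group}. Raise all summands of size at least $2$, with $\ell=\cF_{f_B}$. By lemma 1(a) we get a nonzero coefficient for $[r+d]_a\oplus[r]_{-a}\oplus[r]_a$. By lemma 1(b) we also get one for $[r+d]_a\oplus[r]_{-a}$. Raise the same summands $n-1$ more times, each time with the coefficient last obtained as $\ell$. We arrive at an irreducible discrete representation $\pi$ for a space $W\perp V^\sharp$. Here $W$ carries the nilpotent element
$$x=[r+d]_a\oplus[r]_{-a}\oplus[r,r]^{n-1}\ ,$$
and $V^\sharp$ is Witt equivalent to $\langle a\rangle\perp V'$. Let $h_x$ be neutral for $x$. Let $Z$ have the eigenvalues $\pm2,\pm4,\dots,\pm(d-2)$ on the pairs $[r,r]$, in the order in which they were added. By (E3), $\cF_{h_x+Z,x}\neq0$ on $\pi$.

{\it A tensor product model}. Let $C$ and $M$ be symplectic spaces of dimensions $k$ and $d$, with regular nilpotent elements $f_C$ and $y$. Let $c_j$ and $m_j$ be weight bases with $f_Cc_j=c_{j-2}$ and $ym_j=m_{j-2}$. Let $h$ and $z$ be the two neutral elements, acting on the quadratic space $C\otimes M$. Let $P_0$ be the projection of $C$ onto $\langle c_1,c_{-1}\rangle$. Let $E_0$ send $c_{-1}$ to $c_1$ and the other $c_j$ to zero. Put
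$$f=f_C\otimes1\ ,\qquad \tilde x=f+P_0\otimes y+E_0\otimes y^2\ \in\ so(C\otimes M)\ .$$
The element $\tilde x$ has weight $-2$ for $h+z$. As a matrix over $F[y]$ it is cyclic, with characteristic polynomial $T^{k-2}((T-y)^2-y^2)=T^r(T-2y)$. So its Jordan type is $(r+d,r^{d-1})$.

The long block is generated by $c_{k-1}\otimes m_{d-1}$. Its vector of weight zero is $2^{n-1}(c_1\otimes m_{-1}+c_{-1}\otimes m_1)$, up to terms $c_j\otimes m$ with $j\leq-3$, which do not affect the norm. Put $\beta=\langle c_1,c_{-1}\rangle$ and $\mu=\langle m_1,m_{-1}\rangle$. Modulo squares the norm is $-2\beta\mu$, and we choose the forms so that
$$a=-2\beta\mu\ .$$
The blocks of size $r$ in the orthogonal complement have their weights centred at $d-2,d-4,\dots,2-d$. The middle one is $[r]_{-a}$, since $C\otimes M$ is split. We can therefore identify $(C\otimes M,\tilde x,h+z)$ with $(W,x,h_x+Z)$.

{\it Forms on the metaplectic group}. Grade $\g=so(W\perp V^\sharp)$ by $h$. The group $Sp(M)$ centralizes the triple of $f$. The space $\g_1=(c_1\otimes M)\wedge V^\sharp$ with the form $(f,[\cdot,\cdot])$ is $M\otimes V^\sharp$, with $\beta$ times the tensor product form. Let $\Omega$ be its Weil representation, with theta series $\vartheta_\Phi$. Put $U=\exp\g_{\geq1}$. For $\varphi\in\pi$ define
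$$\tilde\varphi(g)=\int_{U(F)\backslash U(\A)}\varphi(ug)\,\overline{\vartheta_\Phi(ug)}\,du\ ,\qquad g\in Mp(M)(\A)\ .$$
These functions are genuine, because $\dim V^\sharp$ is odd.

Let $N'$ be the maximal unipotent subgroup of $Sp(M)$ of positive $z$-weight. The restriction of $e_x$ to it is the generic character $\exp Y\mapsto e(tr(yY))$. Unfolding the theta series shows that the corresponding Whittaker coefficient of $\tilde\varphi$ is an integral, against $\overline\Phi$, of the coefficients for $(U_\varepsilon,e_x)$ of translates of $\varphi$. By lemma 3 it is nonzero for some $\varphi$ and $\Phi$.

{\it Their Satake parameters}. At a good place write $\phi_{1,v}=\bigoplus_{i=1}^n(\xi_i\oplus\xi_i^{-1})$. Pair the other $r=2m+1$ terms among themselves. Then $\pi_v$ is a subquotient of
$$I=\xi_1\times\dots\times\xi_n\times\zeta_1\times\dots\times\zeta_m\rtimes\pi_0\ ,$$
where $\pi_0$ is a character. Every element of $WF(I)$ preserves an isotropic $n$-space $Y$, and its $r$-th power maps $Y^\perp$ into $Y$. So this power has rank at most $d=rank(f^r)$.

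The coinvariants of $I$ for $(\exp\g_{\geq2},e_f)$ have the form $\Omega_v\otimes\tilde I$. The action of $Mp(M)(F_v)$ on the functions $\tilde\varphi$ is through subquotients of $\tilde I$. Take the Jacquet module of $\tilde I$ for a line in $M$. By lemma 6 with $k=r+1$, and by (E2), it is computed from the Jacquet module of $I$ along $GL(k)$. One takes Whittaker coinvariants on $GL(k)$, and the coinvariants for the remaining $d-2$ blocks of $f$ on the orthogonal factor.

By (G) a generic factor on $GL(k)$ must use some $\xi_i^{\pm1}$. It cannot use two of them. In that case the $r$-th powers in the wave front set of the orthogonal factor would have rank at most $d-4$, contrary to lemma 5. So it uses one $\xi_i^{\pm1}$ and the first letters of all the $r$ other terms.

Put $N=\dim(W\perp V^\sharp)$, $N^\sharp=N-kd$ and $\omega=\prod_{c>1}\omega_c$. The sizes of the $r$ terms add up to $N-1-d$. So the central character on $GL(k)$ is $\xi_i^{\pm1}\omega_v\nu^{-(N-d-k)/2}$. The group $GL(1)$ of the line acts on the Jacquet module of $\Omega_v$ by $\gamma\nu^{N^\sharp/2}$, where $\gamma$ is a unitary genuine character. It therefore acts on the normalized Jacquet module of $\tilde I$ through the characters $\gamma^{-1}\omega_v\xi_i^{\pm1}\nu^\kappa$, where
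\begin{align*}
2\kappa={}&-(N-d-k)+k(N-k-1)\\
&-\bigl[(k-2)N^\sharp+k(k-1)(d-2)+k(k-2)\bigr]-N^\sharp-d\ =\ 0\ .
\end{align*}
The second and the last term come from the two modulus characters. The bracket comes from (E2), that is, from the part of $\g_{\geq2}$ on which this $GL(1)$ has negative weights.

The orthogonal factor has the same shape as $I$, with $\xi_i$ removed and the other sizes lowered by two. These sizes were at least $d+2$ at the start, so the argument can be repeated $n$ times. Hence the $\tilde\varphi$ are generalized Hecke eigenfunctions, with parameter $\phi_1\otimes\omega$ relative to $\gamma^{-1}$.

{\it The quadratic twist}. Let $\Omega_a$ and $\gamma_a$ be defined like $\Omega$ and $\gamma$, with the line $\langle a\rangle$ in place of $V^\sharp$. Then $\gamma=\gamma_a\delta_{V'}$. So the parameter of $\tilde\varphi$ relative to $\overline{\Omega_a}$ is $\phi_1\otimes\chi$.

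Let $Y_s(m)=s\langle m_1,m\rangle m_1$ parametrize the simple long root group. Our Whittaker character takes the value $e(\mu s)$ on it. In $\Omega_a$ this group acts through the characters $e(\frac12\beta a\langle Y_sm,m\rangle)$ for $m\in Fm_{-1}$. These have the form $e(\frac12\beta a\,t^2s)$. Since $-\frac12\beta a=\beta^2\mu$, our Whittaker character on the long root is the one carried by $\overline{\Omega_a}$.

{\it Conclusion}. As in the first part of the proof of lemma 4, a nonzero constant term of $\tilde\varphi$ would give a cuspidal datum on a proper Levi group with parameter $\phi_1\otimes\chi$. By the classification and \cite{JS} this is impossible, since the summands of $\phi_1$ are selfdual and distinct. So the $\tilde\varphi$ are cuspidal, and hence rapidly decreasing. Some irreducible constituent is then a generic cuspidal representation of $Mp(M)$. Its parameter is $\phi_1\otimes\chi$, relative to the Weil representation which carries its Whittaker character.

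The theorem of Furusawa \cite{Fu}, in the form of \cite{GRS}, theorem 11.2, says that if a generic cuspidal representation of a metaplectic group has, in this normalization, a parameter which is a sum of symplectic cuspidal representations, then each of them has nonzero central value. Hence $L(\frac12,\phi_1\otimes\chi)\neq0$. This proves theorem 5, and with it theorem 1.

{\it Remark on the scope}. Theorem 1 concerns the whole weak equivalence class. It does not say which members carry the coefficient, and such a member may be residual. We have not treated similitude groups or symplectic groups. The central values are absent exactly when the partition formed by the $S_b$ is special, and then the rational orbits which occur are described by discriminants alone. In the other cases the existence of a model is equivalent to a nonvanishing problem for quadratic twists. By \cite{FH} this problem has a positive answer for $d_b=2$ whenever some quadratic twist has root number one. We do not solve it for larger $d_b$.

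\end{document}
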